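\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\calA{\mathcal{A}}
\def\calB{\mathcal{B}}
\def\calD{\mathcal{D}}
\def\calG{\mathcal{G}}
\def\calT{\mathcal{T}}
\def\calU{\mathcal{U}}
\def\calX{\mathcal{X}}
\def\sp#1#2{\langle #1,#2\rangle}

\begin{document}

\title{On elliptic motions of N-body problems\\
with arbitrary initial configuration}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Every configuration of the Newtonian N-body problem is known to be the starting
point of parabolic and of hyperbolic motions. We prove the corresponding
statement for bounded motions of three bodies. For any masses, any initial
configuration other than the triple collision, and any negative energy close
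enough to zero, there is a motion which stays bounded and free of collisions for
all future time. It is asymptotic to an elliptic motion of Lagrange. More
generally, N bodies in the plane, with arbitrary masses and distinct initial
positions, can be launched so that they split into prescribed bounded clusters of
at most three bodies, with prescribed limit velocities. Larger clusters are
allowed under a linear nondegeneracy condition, which we verify for an open set
of masses for each N. The proof combines a multivalued solution of the
Hamilton-Jacobi equation with a local minimization of the action.
\end{abstract}

\section{Introduction}

Let $m_1,\dots,m_N>0$ be point masses in the plane $\C$, and let $X$ be the space
of configurations $x=(r_1,\dots,r_N)\in\C^N$ with $\sum m_ir_i=0$. Norms and
gradients refer to the mass scalar product
$\sp xy=\sum m_i\,\mathrm{Re}(r_i\bar s_i)$, where $y=(s_1,\dots,s_N)$. The
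Newtonian potential
$$U(x)=\sum_{i<j}\frac{m_im_j}{r_{ij}}\,,\qquad r_{ij}=|r_i-r_j|\,,$$
is finite on the set $\Omega\subset X$ of configurations without collisions. A
solution of $\ddot x=\nabla U(x)$ has constant energy
$h=\frac12|\dot x|^2-U(x)$ and constant angular momentum $\mu=\sp{ix}{\dot x}$.
By a \textsl{motion from} $x_0\in X$ we mean a continuous curve
$x:[0,+\infty)\to X$ with $x(0)=x_0$, which lies in $\Omega$ and solves this
equation for all $t>0$.

The action of an absolutely continuous curve is
$\calA(\gamma)=\int\frac12|\dot\gamma|^2+U(\gamma)\,dt$. It is lower
semicontinuous for uniform convergence. We write $\phi(x,y,T)$ for its minimum
over the curves going from $x$ to $y$ in time $T$. Two facts about minimizers
will be used. The first is Maderna's estimate \cite[proposition 9]{Mad}: there is
a constant $C$, depending only on the masses, such that
\begin{equation}\label{holder}
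\phi(x,y,T)\leq C\,(T^{-1}d^{\,2}+T\,d^{-1})\qquad\text{whenever }|x-y|<d\,.
\end{equation}
The second is Marchal's theorem \cite{Mar,Che,FT}: a curve which realizes
$\phi(x,y,T)$ has no collisions at interior times.

\subsection{Motions with a given initial configuration.}

Suppose that the positions of the bodies are given and that we may choose their
velocities. Which final evolutions can be produced? For two bodies we can always
obtain a hyperbola, a parabola or an ellipse.

For $N$ bodies, two of these three cases are settled. Parabolic motions from any
configuration were found by Maderna and Venturelli \cite{MV1}. They also arise as
calibrated curves of the weak KAM solutions constructed in \cite{Mad}, see
\cite{DM,PS}. Hyperbolic motions from any configuration, with any limit shape,
were obtained in \cite{MV2}. Burgos \cite{Bur} and Polimeni and Terracini
\cite{PT} treated the mixed case, in which the system splits into clusters that
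expand like $t^{2/3}$. Recent developments can be found in \cite{BPT,Wu}. All
these motions are expansive, meaning that every mutual distance tends to
infinity.

To our knowledge the elliptic case has remained open, even for three bodies. It
lies outside the direct reach of these methods. At negative energy the
Hamilton-Jacobi equation has no global subsolution. Moreover a bounded motion
cannot be globally minimizing, since its action on $[0,T]$ grows linearly, while
(\ref{holder}) provides competitors of action $O(T^{1/3})$.

Let $U_0$ be the minimum of $U$ on the unit sphere of $X$. A \textsl{minimal
configuration} is a point $c$ of this sphere with $U(c)=U_0$. For three bodies
these are the equilateral triangles. If $z(t)\in\C$ solves the Kepler problem
$\ddot z=-U_0z/|z|^3$ with energy $h<0$ and angular momentum $\mu\neq0$, then
$z(t)c$ is a periodic solution with the same constants. We call it an
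\textsl{elliptic motion of type} $(c,h,\mu)$. Two curves are \textsl{asymptotic}
if the differences of their positions and of their velocities tend to zero as
$t\to+\infty$.

\begin{theorem}\label{three}
Let $N=3$, with arbitrary masses, and let $c$ be an equilateral configuration of
norm one, of either orientation. There is $\epsilon>0$ with the following
property. For every $x_0\in X\setminus\{0\}$ and all $h,\mu$ such that
$$0<-h\leq\epsilon\,|x_0|^{-1},\qquad 0<\mu^2\leq\epsilon\,|x_0|\,,$$
there is a motion from $x_0$ which is asymptotic to an elliptic motion of type
$(c,h,\mu)$.
\end{theorem}

In particular, three bodies placed at any three distinct points can be given
velocities such that their mutual distances stay between two positive constants
for all $t\geq0$. Since three points lie in a plane, this also holds in space.

\subsection{Bounded clusters.}

Theorem \ref{three} is a special case of a result for $N$ bodies. Given a minimal
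configuration $c$, let $V=(\C c)^\perp\subset X$, and let
$$H=\mathrm{Id}+U_0^{-1}D^2U(c):V\to V\,.$$
Thus $U_0H$ is the Hessian of $U$ on the sphere, transversally to the rotations,
and $H\geq0$. We say that $c$ is \textsl{regular} if $H$ is positive definite and
the equation
\begin{equation}\label{jacobi}
\frac{d^2\eta}{d\varphi^2}+2i\,\frac{d\eta}{d\varphi}
=\frac{H\eta}{1+\cos\varphi}
\end{equation}
has no nonzero solution in the Sobolev space $H^1_0((-\pi,\pi),V)$. This is the
linearized equation along $z(t)c$ when $z$ is a parabola with true anomaly
$\varphi$, see \cite{MS}.

Fix $a=(a_1,\dots,a_N)\in X$. The \textsl{clusters} of $a$ are the classes of the
relation $a_i=a_j$ which have at least two elements. For $x\in X$ and a cluster
$K$, we denote by $y_K$ the configuration of the bodies of $K$ relative to their
center of mass.

\begin{theorem}\label{main}
Let $a\in X$, and for each cluster $K$ of $a$ let $c_K$ be a regular minimal
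configuration of the bodies of $K$. Let $Z\subset X$ be a compact set on which no
$y_K$ vanishes. There is $\epsilon>0$ such that, for every $x_0\in Z$ and all
numbers $h_K,\mu_K$ with
\begin{equation}\label{range}
0<-h_K\leq\epsilon\,\mu_K^2\leq\epsilon^2,
\end{equation}
there is a motion from $x_0$ for which $x(t)=ta+O(\log t)$ and each $y_K(t)$ is
asymptotic to an elliptic motion of type $(c_K,h_K,\mu_K)$.

If $a=0$, so that all the bodies form one cluster, (\ref{range}) can be replaced
by $0<-h\leq\epsilon$ and $0<\mu^2\leq\epsilon$.
\end{theorem}

\begin{theorem}\label{regular}
Every minimal configuration of two or three bodies is regular. For each $N\geq4$
there is a nonempty open set of masses for which every minimal configuration is
regular.
\end{theorem}

Hence theorem \ref{main} applies to any number of bodies, with any masses, as
soon as no four of the limit velocities $a_i$ coincide. It is the counterpart,
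with bounded clusters, of the existence theorems in \cite{MV2,PT}. Taking $a=0$
and the unit sphere as $Z$, and rescaling, we get theorem \ref{three}, and also
its analogue for $N$ bodies in the plane with an open set of masses. We do not
know whether minimal configurations of four or more bodies are regular for all,
or almost all, masses. We do not treat four or more bodies in space.

The proof has two parts. In section \ref{stable} we show that the desired final
behaviour is realized by a Lagrangian graph over a region of configurations which
does not shrink as $(h_K,\mu_K)\to0$. This rests on the fact that very eccentric
elliptic motions follow a heteroclinic cycle in McGehee's coordinates \cite{McG}.
That picture is due to Moeckel \cite{Moe} for three bodies, and its linear theory
was developed in \cite{HLS,HO}. The description of the parabolic stable manifold
as a Lagrangian graph appears in \cite{MMS}.

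In section \ref{minim} we reach this graph from $x_0$ by minimizing the action,
as in the definition of the Lax-Oleinik semigroup. The graph is not exact: its
periods are the numbers $2\pi\mu_K$. We compensate them with the winding angle of
one pair of bodies in each cluster. Marchal's theorem shows that this angle is
continuous near the minimizers of the limit problem, and we obtain local
minimizers. The last section contains the proof of theorem \ref{regular}.

\section{Motions asymptotic to elliptic motions}\label{stable}

In the first two subsections we consider a single cluster. Its configuration is
denoted by $y$, its own potential by $U$, and $c$ is a regular minimal
configuration. We set
$$\nu_0=(2U_0)^{1/2},\qquad R_0=(3\nu_0/2)^{2/3},$$
so that $R_0t^{2/3}c$ is a solution of zero energy.

\subsection{The linearized equation.}

We study the equation $\ddot y=\nabla U(y)+F$, where $F$ is an external force.
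Let $\tilde h$ and $\tilde\mu$ be the instantaneous energy and angular momentum
of $y$. Write
$$y=R\,q,\qquad R=e^\rho,\qquad q=e^{i\theta}\frac{c+\eta}{|c+\eta|},\qquad
\eta\in V.$$
Use the time $d\tau=R^{-3/2}dt$, denote $d/d\tau$ by a prime, and put
$$\nu=\rho',\qquad\zeta=(\eta,\eta'),\qquad\omega=R^{-1/2}\tilde\mu,\qquad
k=-R\,\tilde h,\qquad g=R^2e^{-i\theta}F.$$
Then $\dot y=R^{-1/2}(\nu q+q')$, $\omega=\sp{iq}{q'}$, and the equation reads
$$q''+\tfrac12\nu q'+(\nu'-\tfrac12\nu^2)\,q=\nabla U(q)+e^{i\theta}g\,.$$
The definition of the energy gives
\begin{equation}\label{energy}
\tfrac12(\nu^2+\omega^2)+k=U_0+O(|\zeta|^2).
\end{equation}
Projecting the equation on $q$, $iq$ and $e^{i\theta}V$, and using
$\nabla U(c)=-U_0c$, we get
\begin{equation}\label{system}
\begin{gathered}
\nu'=\tfrac12\omega^2-k+O(|\zeta|^2+|g|),\qquad\theta'=\omega+O(|\zeta|^2),\\
\zeta'=M(\nu,\omega)\,\zeta+O(|\zeta|^2+|g|),\\
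\tilde h'=R^{-1}O(|g|),\qquad\tilde\mu'=R^{1/2}O(|g|),
\end{gathered}
\end{equation}
where
$$M(\nu,\omega)(\eta,w)=\big(w,\;U_0H\eta-\tfrac12\nu w-2i\omega w\big).$$
The remainder in (\ref{energy}) is a smooth function of $\zeta$. Those in
(\ref{system}) are smooth functions of $(\nu,\omega,\zeta,g)$.

For $\zeta=0$, $g=0$ and nonpositive energy, the point $p=(\nu,\omega)$ moves in
the disc $\calD=\{\nu^2+\omega^2\leq\nu_0^2\}$ according to
$$\nu'=\tfrac12\omega^2-k,\qquad\omega'=-\tfrac12\nu\omega,\qquad
k=U_0-\tfrac12(\nu^2+\omega^2).$$
This flow has the first integral $k\omega^2=-h\mu^2$. Let
$\calD_\kappa=\{p\in\calD: k\omega^2\leq\kappa\}$. The set $\calD_0$ consists of
the rest points $p_\pm=(\pm\nu_0,0)$, of the diameter $\omega=0$, which runs from
$p_+$ to $p_-$, and of two half circles $k=0$, which run from $p_-$ to $p_+$.

\begin{lemma}\label{dichotomy}
For some $\kappa\in(0,U_0^2/4)$, the linear equation $\zeta'=M(p(\tau))\zeta$ has
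an exponential dichotomy over $\calD_\kappa$.
\end{lemma}

\begin{proof}
We use two classical theorems on linear flows. If the base is compact, connected
and chain recurrent, and no nonzero solution is bounded on $\R$, then there is an
exponential dichotomy \cite{Sel}. A dichotomy over a compact invariant set
extends to the compact invariant sets contained in some neighbourhood of it
\cite{SS}. It is therefore enough to show that a bounded solution over $\calD_0$
vanishes.

If $\omega=0$, the function $w=|\eta|^2$ satisfies
$w''+\frac12\nu w'\geq2U_0\sp{H\eta}{\eta}\geq bw$ for some $b>0$. At a maximum
point of $w-\varepsilon(1+\tau^2)^{1/2}$ this gives $w=O(\varepsilon)$. Letting
$\varepsilon\to0$ we get $w=0$.

On a half circle we have $|\omega|=\nu_0/\cosh(\nu_0\tau/2)$, after a shift of
$\tau$. The matrix $M(p_+)$ is hyperbolic. Its stable space is the graph of
$$\Lambda=-\frac{\nu_0}4-\Big(\frac{\nu_0^2}{16}+U_0H\Big)^{1/2}
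<-\frac{\nu_0}2\,,$$
and its stable eigenvalues are those of $\Lambda$. The spectrum of $M(p_-)$ is
opposite to that of $M(p_+)$. Hence a bounded solution satisfies
$\zeta=o(|\omega|)$ as $\tau\to\pm\infty$. In the variable
$\varphi=\int_0^\tau\omega\in(-\pi,\pi)$ we have
$\omega^2=U_0(1+\cos\varphi)$, and the equation becomes (\ref{jacobi}). Both
$\eta$ and $d\eta/d\varphi=\eta'/\omega$ tend to zero at $\pm\pi$. Since $c$ is
regular, $\eta=0$.
\end{proof}

Let $\calX$ denote the space of continuous integrable functions on $[0,+\infty)$
which tend to zero at infinity, with the norm
$\|\cdot\|=\|\cdot\|_{L^\infty}+\|\cdot\|_{L^1}$. The stable space of a dichotomy
depends continuously on the base point, and its Green function decays
exponentially. This has the following consequence. If $p(0)\in\calD_\kappa$ is
close to $p_+$, then for any $b\in\calX$ and $\eta_1\in V$ the equation
$\zeta'=M(p)\zeta+b$ has a unique bounded solution with $\eta(0)=\eta_1$. It
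belongs to $\calX$, and
\begin{equation}\label{green}
\|\zeta\|\leq C(|\eta_1|+\|b\|),\qquad
|\eta'(0)-\Lambda\eta_1|\leq o(1)\,|\eta_1|+C\|b\|,
\end{equation}
where $C$ is uniform and $o(1)\to0$ as $p(0)\to p_+$.

\subsection{A cluster in a tidal field.}

For small $\delta>0$ we define a tube around the circle $R_0e^{i\theta}c$, and a
function on it, by
$$\calT=\{\,|\log(R/R_0)|\leq\delta,\ |\eta|\leq\delta\,\},\qquad
S(y)=2\nu_0R^{1/2}+\tfrac12R_0^{1/2}\sp{\Lambda\eta}{\eta}.$$
A \textsl{$\sigma$-tidal field} is a locally Lipschitz force $F(t,y)$, defined
for $t\geq1$ and $|y|\leq2R_0t^{2/3}$, such that almost everywhere
$$|F|+|y|\,|\partial_yF|+t\,|\partial_tF|\leq\sigma\,|y|\,t^{-3}.$$
We use the norm $\|F\|_*=\sup t^3|F|/|y|$. From now on $\Delta$ denotes the
difference between the values of a quantity for two choices of the data.

\begin{proposition}\label{onecluster}
There is $C>0$ such that, for each small enough $\delta>0$, there is $\sigma>0$
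with the following property. Let $0<-h\leq\mu^2\leq\sigma$. To each
$y_1\in\calT$ and each $\sigma$-tidal field $F$ we can assign a solution $y(t)$,
$t\geq1$, of $\ddot y=\nabla U(y)+F(t,y)$, without collisions and with
$y(1)=y_1$, in such a way that:
\begin{enumerate}
\item[(a)] $|y|\leq2R_0t^{2/3}$, $|y||\dot y|\leq Ct^{1/3}$, and $y$ is asymptotic
to an elliptic motion of type $(c,h,\mu)$.
\item[(b)] $|\dot y(1)-\nabla S(y_1)|\leq C\delta^2$.
\item[(c)] If $d=|\Delta y_1|+\|\Delta F\|_*$, then for all $t\geq1$
$$\big|\Delta\big(|y(t)|\,y(t)\big)\big|\leq C'd\,t^{4/3},\qquad
|\Delta y(t)|+|\Delta\dot y(t)|\leq C''d\,.$$
Here $C'$ may depend on $\delta$, and $C''$ on $\delta$, $h$ and $\mu$.
\item[(d)] If $(y_1,F)$ describes a Lipschitz loop, then
$\oint\sp{\dot y(t)}{dy(t)}\to\mu\oint d\theta(y_1)$ as $t\to+\infty$.
\end{enumerate}
If only $F=0$ is considered, it suffices that $0<-h\leq\sigma$ and
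$0<\mu^2\leq\sigma$.
\end{proposition}

\begin{proof}
We always take $\sigma\leq\delta^4$. Consider the elliptic motion of type
$(c,h,\mu)$ which at time $1$ is expanding and has the same $R$ and $\theta$ as
$y_1$. Its variables will carry a bar, and are regarded as functions of its own
rescaled time $s\geq0$. Thus $d\bar t=\bar R^{3/2}ds$ and $\bar t(0)=1$. For small
$\sigma$ the curve $p(s)=(\bar\nu,\bar\omega)$ lies in $\calD_\kappa$, and
$p(0)\to p_+$ as $\sigma\to0$.

\medbreak\noindent\textsl{Step 1: we take $s$ as independent variable.}
The plane curve $(\bar\rho,\bar\nu)$ has velocity
$e=(\bar\nu,\frac12\bar\omega^2-\bar k)$. Choose a smooth function $\beta\geq0$
with $\beta(0)=1$ which vanishes near $\nu_0$, and set
$$n=(n_1,n_2)=\big(\beta(\bar\nu)(\bar k-\tfrac12\bar\omega^2),\,\bar\nu\big),
\qquad
D=\det(e,n)=\bar\nu^2+\beta(\bar\nu)(\bar k-\tfrac12\bar\omega^2)^2.$$
These are smooth functions of $p$. When $\bar\nu=0$ we have
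$D=U_0^2-2\bar k\bar\omega^2$, so $D>0$ on the compact set $\calD_\kappa$.

We describe the states near the elliptic motion by $(s,\theta,\psi)$, where
$\psi=(\zeta,\psi_1,\psi_2)$, through
$$(\rho,\nu)=(\bar\rho,\bar\nu)+\lambda n,\qquad
\tilde h=h+\bar R^{-1}\psi_1,\qquad\tilde\mu=\mu+\bar R^{1/2}\psi_2\,.$$
The number $\lambda$ is determined by (\ref{energy}). Indeed,
$\omega=(\bar\omega+\psi_2)e^{-\lambda n_1/2}$ and
$k=(\bar k-\psi_1)e^{\lambda n_1}$, so at $\lambda=0$, $\psi=0$ the derivative in
$\lambda$ of the left side of (\ref{energy}) is $D$. Hence $\lambda=O(|\psi|)$ is
a smooth function of $(p,\psi)$, defined for $|\psi|$ less than a constant which
is independent of $h$ and $\mu$. Since $D\neq0$, we have obtained local
coordinates on the phase space. The identity
$$(\rho',\nu')=s'\,(e+\lambda\,dn/ds)+\lambda'n$$
shows that $s'=1+O(|\psi|+|g|)$ is a smooth function of $(p,\psi,g)$. The
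equations of motion are therefore equivalent to
\begin{gather}
\frac{d\zeta}{ds}=M(p)\zeta+O(|\psi|^2+|g|),\label{e1}\\
\frac{d}{ds}(\bar R^{-1}\psi_1)=\bar R^{-1}O(|g|),\qquad
\frac{d}{ds}(\bar R^{1/2}\psi_2)=\bar R^{1/2}O(|g|),\label{e2}\\
\frac{dt}{ds}=\bar R^{3/2}\big(1+O(|\psi|+|g|)\big),\qquad
\frac{d\theta}{ds}=\bar\omega+O(|\psi|+|g|).\label{e3}
\end{gather}
The remainders are smooth functions of $(p,\psi,g)$, and have no other dependence
on $h$ or $\mu$. Since $n_1=0$ near $p_+$, we have $R=\bar R$ at $s=0$.

\medbreak\noindent\textsl{Step 2: the fixed point.}
Define the weights
$$w_0=(\bar R/\bar t\,)^3,\qquad
w_1=\bar R\int_s^\infty\bar R^{-1}w_0\,ds,\qquad
w_2=\bar R^{-1/2}\int_s^\infty\bar R^{1/2}w_0\,ds\,.$$
By lemma \ref{weights} below, they are bounded in $\calX$ uniformly in $h$ and
$\mu$. Write $[g]=\sup|g|/w_0$, and consider the pairs of continuous functions
$(\psi,g)$ with $\psi\in\calX$, $\|\psi\|\leq C_1\delta$ and $[g]\leq2\sigma$.

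Given such a pair, define $t(s)$ and $\theta(s)$ by (\ref{e3}), with $t(0)=1$ and
$\theta(0)=\theta(y_1)$. Let $y(s)$ be the configuration with coordinates
$(s,\theta,\psi)$. Both $R/\bar R$ and $t/\bar t$ are $1+O(\delta)$. Since
$d\bar R^{3/2}/d\bar t=\frac32\bar\nu\leq R_0^{3/2}$, it follows that
$|y|\leq2R_0t^{2/3}$.

We define a new pair $(\hat\psi,\hat g)$, evaluating all remainders at
$(\psi,g)$. Let $\hat g=R^2e^{-i\theta}F(t,y)$. Let $\hat\zeta$ be the bounded
solution of (\ref{e1}) with $\hat\eta(0)=\eta(y_1)$. Obtain $\hat\psi_1$ and
$\hat\psi_2$ by integrating (\ref{e2}) from $+\infty$. By (\ref{green}) and the
bounds on the weights,
$$[\hat g]\leq2\sigma,\qquad\|\hat\psi\|\leq C(\delta+C_1^2\delta^2+\sigma).$$
So our set is mapped into itself, if $C_1$ is fixed large enough and $\delta$ is
small.

For two pairs, the quantities $|\Delta\theta|$, $|\Delta t|/\bar t$ and
$|\Delta y|/\bar R$, taken at equal $s$, are at most
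$C(\|\Delta\psi\|+[\Delta g])$. For $\theta$ this is where the $L^1$ norm is
needed. Therefore
$$[\Delta\hat g]\leq C\sigma\,(\|\Delta\psi\|+[\Delta g]),\qquad
\|\Delta\hat\psi\|\leq C\delta\,\|\Delta\psi\|+C\,[\Delta g].$$
For small $\delta$ the map is a contraction for the norm
$\|\psi\|+\delta^{-1}[g]$. Its fixed point is the required solution. It has no
collisions because $\eta$ stays small and $R$ stays comparable to $\bar R$.

\medbreak\noindent\textsl{Step 3: the properties.}
We have $|y||\dot y|=O(R^{1/2})$. As $s\to+\infty$ we have $\psi\to0$. Moreover
$\theta-\bar\theta$ and $t-\bar t$ converge, since $\psi$ and $g$ are integrable
and $\bar R$ is bounded. This proves (a).

At $s=0$ we have $\psi_1,\psi_2=O(\sigma)$, hence $\omega,k=O(\delta^2)$, and
(\ref{energy}) gives $\nu=\nu_0+O(\delta^2)$. For small $\sigma$, (\ref{green})
gives $\eta'=\Lambda\eta+O(\delta^2)$. Thus, as a covector,
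$$\sp{\dot y(1)}{dy}=\nu_0R^{1/2}d\rho+R_0^{1/2}\sp{\Lambda\eta}{d\eta}
+O(\delta^2),$$
which is (b).

To prove (c), note that changing $|y_1|$ shifts $p(s)$ and $\bar\rho(s)$ by an
amount $O(d)$ in $s$. This changes $p$, $\bar\rho$, $\log\bar t$ and
$\int_0^s\bar\omega$ by $O(d)$, uniformly in $s$. In (\ref{e1}) we treat
$(\Delta M)\zeta$ as part of the forcing term. The contraction is then Lipschitz
with respect to $(y_1,F)$, and so is its fixed point. We obtain, at equal $s$,
$$|\Delta y|\leq C'd\,\bar R,\qquad|\Delta t|\leq C'd\,\bar t\,.$$
The time derivative of $|y|y$ is $O(t^{1/3})$ by (a), so the first inequality of
(c) follows. For fixed $h$ and $\mu$, the function $\bar R$ is bounded above and
away from zero. Then (\ref{e3}) and the $L^1$ bounds give $|\Delta t|\leq C''d$.
At equal $s$ the two states differ by at most $C''d$, and they move with bounded
speed in the phase space. This gives the second inequality.

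Finally, consider the loop of states at time $t$ in (d). By (c) its length is
bounded independently of $t$. On it $\psi\to0$ uniformly, since $\psi$ ranges
over a compact subset of $\calX$. By Stokes' theorem we change the integral by
$o(1)$ if we replace $\psi$ by $0$. But on $\psi=0$ the form $\sp{\dot y}{dy}$
equals $\bar R^{1/2}\bar\nu^2ds+\mu\,d\theta$. Along the loop the real variable
$s$ returns to its initial value, while $\theta$ increases by
$\oint d\theta(y_1)$. This proves (d).

When $F=0$ we take $g=0$ throughout. Then lemma \ref{weights}, which is the only
place where $-h\leq\mu^2$ is used, is not needed.
\end{proof}

It remains to estimate the weights.

\begin{lemma}\label{weights}
For $0<-h\leq\mu^2$ with $\mu$ small, the functions $w_0,w_1,w_2$ belong to
$\calX$, and their norms are bounded independently of $h$, $\mu$ and $y_1$.
\end{lemma}

\begin{proof}
We drop the bars and use the time $t$, with $ds=R^{-3/2}dt$. We know that
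$R\leq Ct^{2/3}$. From $\nu^2=2U_0-\mu^2/R-2|h|R$ we get
$\mu^2/2U_0\leq R\leq U_0/|h|$. We also see that during the first expansion $\nu$
is bounded away from zero until $R=U_0/2|h|$. The period is a constant times
$|h|^{-3/2}$. Hence the time $T$ of the first apocenter is comparable to
$|h|^{-3/2}$, and $R$ is comparable to $t^{2/3}$ on $[1,T]$. For $t\geq T$ we
have $R^{-1/2}\leq C/|\mu|\leq C|h|^{-1/2}$. So $R^{-1/2}\leq Ct^{1/3}$ for all
$t\geq1$. It follows that $w_0\leq C/t$, and
$$w_1=R\int_t^\infty\frac{R^{1/2}}{t^3}\,dt\leq CR\,t^{-5/3},\qquad
w_2=R^{-1/2}\int_t^\infty\frac{R^2}{t^3}\,dt\leq Ct^{-1/3}.$$
Thus the three weights are uniformly bounded and tend to zero. Moreover
$w_0\,ds\leq Ct^{-2}dt$ and $w_1\,ds\leq Ct^{-4/3}dt$. By Fubini's theorem
$$\int_0^\infty w_2\,ds=\int_1^\infty\frac{R^2}{t^3}\,\Theta(t)\,dt,\qquad
\Theta(t)=\int_1^tR^{-2}dt\,.$$
The function $\Theta$ is uniformly bounded on $[1,T]$, and it increases by
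$2\pi/|\mu|$ in each period. The integral over $[1,T]$ is therefore bounded, and
the rest is at most
$$C\int_T^\infty\frac{1}{h^2t^3}\,\frac{t}{T|\mu|}\,dt\leq C\,\frac{|h|}{|\mu|}
\leq C.\qedhere$$
\end{proof}

\subsection{A Lagrangian graph for the whole system.}

We return to the setting of theorem \ref{main}. The objects defined above for a
cluster $K$ now carry the index $K$, and we write $\nu_K,R_K$ for its constants
$\nu_0,R_0$. There is an orthogonal decomposition $x=\xi+\sum_Ky_K$, where $\xi$
is obtained by collapsing each cluster to its center of mass. Accordingly
$U=\sum_KU_K(y_K)+W(x)$, where $W$ collects the terms with $a_i\neq a_j$.

We will replace $a$ by $\ell a$, with $\ell$ large. Define the box
$$\calB=\{\,x\in X:\ |\xi-\ell a|\leq\delta,\ y_K\in\calT_K\text{ for all }K\,\}.$$
For small $\delta$ and large $\ell$ it is contained in $\Omega$.

\begin{proposition}\label{graph}
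There is $C>0$ such that, for each small enough $\delta>0$, there are
$\sigma,\ell_0>0$ with the following property. If $\ell\geq\ell_0$ and
$0<-h_K\leq\mu_K^2\leq\sigma$ for all $K$, then there is a Lipschitz vector field
$v$ on $\calB$ such that:
\begin{enumerate}
\item[(a)] The solution with $x(1)\in\calB$ and $\dot x(1)=v(x(1))$ exists for all
$t\geq1$ and satisfies $x(t)=t\ell a+O(\log t)$. Each $y_K$ is asymptotic to an
elliptic motion of type $(c_K,h_K,\mu_K)$.
\item[(b)] $|v(x)-\ell a-\sum_K\nabla S_K(y_K)|\leq C\delta^2$.
\item[(c)] The form $\sp{v}{dx}-\sum_K\mu_K\,d\theta_K$ is exact on $\calB$.
\end{enumerate}
If $a=0$, it suffices that $0<-h\leq\sigma$ and $0<\mu^2\leq\sigma$.
\end{proposition}

\begin{proof}
Put $P_K=|y_K|\,y_K$. For any two vectors $y,\hat y$, the norm of
$|y|y-|\hat y|\hat y$ is comparable to $(|y|+|\hat y|)\,|y-\hat y|$. Consider the
curves on $[1,+\infty)$ for which $\xi$ and the $P_K$ are locally Lipschitz and
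$$|\xi(1)-\ell a|\leq1,\qquad|\dot\xi-\ell a|\leq1,\qquad
|y_K|\leq2R_Kt^{2/3},\qquad|\dot P_K|\leq2Ct^{1/3},$$
with $C$ as in proposition \ref{onecluster}. They form a complete space for the
distance
$$d=\sup t^{-1}|\Delta\xi|+\sum_K\sup t^{-4/3}|\Delta P_K|.$$
For large $\ell$, the distances which occur in $W$ are comparable to $\ell t$.
Hence the derivatives of order $j$ of $W$ are $O((\ell t)^{-1-j})$. Moreover
$\nabla_{y_K}W$ vanishes when $y_K=0$, whatever the other variables are, because
all the bodies of $K$ then feel the same acceleration. Therefore, for $K'\neq K$,
$$|\nabla_{y_K}W|\leq\frac{C|y_K|}{(\ell t)^3},\quad
|\nabla_\xi\nabla_{y_K}W|\leq\frac{C|y_K|}{(\ell t)^4},\quad
|\nabla_{y_{K'}}\nabla_{y_K}W|\leq\frac{C|y_K||y_{K'}|}{(\ell t)^5}\,.$$

Given a curve in our space, let $F_K(t,y)$ be the value of $\nabla_{y_K}W$ at
$x(t)$, with $y_K(t)$ replaced by $y$. Let $G(t)=\nabla_\xi W(x(t))$. The above
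bounds show that $F_K$ is a $C\ell^{-3}$-tidal field, and that
$$\|\Delta F_K\|_*\leq C\ell^{-3}d,\qquad|G|\leq C(\ell t)^{-2},\qquad
|\Delta G|\leq C\ell^{-3}t^{-2}d\,.$$
Fix $x_1\in\calB$, and define a new curve with value $x_1$ at time $1$. Its
component $y_K$ is given by proposition \ref{onecluster} for the field $F_K$. Its
component $\xi$ has derivative $\ell a-\int_t^\infty G$. By parts (a) and (c) of
that proposition, this defines a contraction of our space for $\ell\geq\ell_0$,
where $\ell_0$ does not depend on the $h_K$ and $\mu_K$. The fixed point is a
solution of the $N$-body problem, and it is Lipschitz with respect to $x_1$. We
set $v(x_1)=\dot x(1)$. Then $v$ is Lipschitz. Since
$|\dot\xi-\ell a|\leq C\ell^{-2}t^{-1}$, (a) and (b) hold once $\ell_0$ is large.

Let now $x_1$ describe a Lipschitz loop in $\calB$. The integral
$\oint\sp{\dot x(t)}{dx(t)}$ does not depend on $t$, because the flow is
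Hamiltonian. By the bound on $\Delta G$, the loop described by $\xi(t)$ has
length $O(\log t)$. Hence
$$\oint\sp{\dot\xi}{d\xi}=\oint\sp{\dot\xi-\ell a}{d\xi}=O(t^{-1}\log t).$$
Letting $t\to+\infty$ and using proposition \ref{onecluster}(d), we get
$\oint\sp v{dx}=\sum_K\mu_K\oint d\theta_K$. This proves (c).

If $a=0$, then $\xi=0$ and $W=0$, and proposition \ref{onecluster} applies with
$F=0$.
\end{proof}

\section{Minimization of the action}\label{minim}

If $x(t)$ is a motion, so is $\ell^{-2}x(\ell^3t)$. This rescaling changes
$(x_0,a,h_K,\mu_K)$ into $(\ell^{-2}x_0,\ell a,\ell^2h_K,\ell^{-1}\mu_K)$, and it
divides the action by $\ell$. We therefore look for a solution on $[0,1]$ which
starts at a given point of $\ell^{-2}Z$ and ends on the graph of $v$.

\subsection{Localization of the endpoint.}

Let $x_*=\ell a+\sum_KR_Kc_K\in\calB$. We say that $u:\calB\to\R$ is
\textsl{$C_2$-admissible} if it is continuous and
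$$\Big|\,u(x)-\sp{\ell a}{\xi}-\sum_KS_K(y_K)\,\Big|\leq C_2\,\delta^3
\qquad\text{for all }x\in\calB.$$
The next lemma is where the minimality of the configurations $c_K$ is used.

\begin{lemma}\label{interior}
Given $C_2$, let $\delta$ be small enough, and then let $\ell$ be large enough.
If $x_0\in\ell^{-2}Z$ and $u$ is $C_2$-admissible, then
$$\phi(x_0,x,1)-u(x)>\phi(x_0,x_*,1)-u(x_*)\qquad
\text{for all }x\in\partial\calB.$$
\end{lemma}

\begin{proof}
Here $o(1)$ refers to $\ell\to+\infty$, and $b$ denotes positive constants
independent of $\delta$ and $\ell$.

Before rescaling, consider the curve $\Gamma(t)=ta+\sum_KR_Kt^{2/3}c_K$. For some
$t_0$ we have $W(\Gamma(t))\leq C/t$ when $t\geq t_0$. Its action on
$[t_0,\ell^3]$ is thus at most
$$\tfrac12|a|^2\ell^3+\ell\sum_K2\nu_KR_K^{1/2}+C\log\ell\,.$$
By (\ref{holder}), the function $\phi(\,\cdot\,,\Gamma(t_0),t_0)$ is bounded on
$Z$. After rescaling we obtain
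\begin{equation}\label{upper}
\phi(x_0,x_*,1)-u(x_*)\leq-\tfrac12|\ell a|^2+C_2\delta^3+o(1).
\end{equation}

Now take any curve from $x_0$ to $x\in\calB$, defined on $[0,1]$, and discard the
term $W\geq0$ from its action. Since $|x_0|=O(\ell^{-2})$ and $|\xi|=O(\ell)$,
the component $\xi$ contributes at least $\frac12|\xi|^2-o(1)$. For a cluster,
put $R(t)=|y_K(t)|$. By minimality $U_K\geq\nu_K^2/2R$, so the cluster
contributes at least
$$\frac12\int_0^1\Big(\dot R^2+\frac{\nu_K^2}R\Big)dt
=2\nu_KR(1)^{1/2}-o(1)+\frac12\int_0^1\big(\dot R-\nu_KR^{-1/2}\big)^2dt\,.$$
We claim that this is at least
$2\nu_KR(1)^{1/2}+b\log^2(R(1)/R_K)-o(1)$. We may assume that the left side is at
most $2\nu_KR_K^{1/2}+1$, and then $R(t)$ is bounded. The claim follows from the
Cauchy-Schwarz inequality, because
$$\int_0^1R^{1/2}\big(\dot R-\nu_KR^{-1/2}\big)dt
=\tfrac23\big(R(1)^{3/2}-R_K^{3/2}\big)-o(1).$$
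Adding these contributions, and recalling that $\Lambda_K<0$, we get
\begin{align*}
\phi(x_0,x,1)-u(x)\geq{}&-\tfrac12|\ell a|^2-C_2\delta^3-o(1)\\
&+\tfrac12|\xi-\ell a|^2
+b\sum_K\Big(\log^2\frac{|y_K|}{R_K}+|\eta_K|^2\Big).
\end{align*}
On $\partial\calB$ the second line is at least $b\delta^2$. Comparison with
(\ref{upper}) finishes the proof.
\end{proof}

\subsection{Proof of theorem \ref{main}.}

\begin{proof}
Choose a pair $i,j$ in each cluster $K$, and let
$\alpha_K=d\arg(r_i-r_j)$. This is a closed form on $\{r_{ij}\neq0\}$. On $\calB$
it differs from $d\theta_K$ by the differential of a bounded function of
$\eta_K$. By proposition \ref{graph}(c), there is a $C^1$ function $u$ on $\calB$
such that
\begin{equation}\label{primitive}
\sp v{dx}=du+\sum_K\mu_K\,\alpha_K\,.
\end{equation}
We normalize it by $u(x_*)=|\ell a|^2+\sum_KS_K(R_Kc_K)$.

Let us check that $u$ is admissible. The derivative of $u$ with respect to
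$\theta_K$ is $\tilde\mu_K(1)-\mu_K$. Up to its sign this is the integral over
$[1,+\infty)$ of the torque $\sp{iy_K}{F_K}=O(\ell^{-3}t^{-5/3})$, so it is
$O(\ell^{-3})$. The remaining coordinates vary in sets of diameter $O(\delta)$.
By proposition \ref{graph}(b), $u$ is $C_2$-admissible for a constant $C_2$
independent of $\delta$, provided that $\ell^{-1}\leq\delta$ and
$|\mu_K|\leq\delta^2$.

We now fix $\delta$ and $\ell\geq\delta^{-1}$ so that proposition \ref{graph} and
lemma \ref{interior} apply, for each of the finitely many choices of pairs.
Suppose that the theorem fails for every $\epsilon$. After rescaling, we get
points $x_n\in\ell^{-2}Z$ and parameters $(h_K^n,\mu_K^n)\to0$ for which the
required motion does not exist. For large $n$ these parameters satisfy the
hypotheses of proposition \ref{graph}. We may assume that $x_n\to x_0$. In each
cluster we choose a pair which is not in collision at $x_0$, as we can since
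$y_K\neq0$ there. Let $v_n$ and $u_n$ be the corresponding fields and functions.
The $u_n$ are uniformly Lipschitz, so we may assume that they converge uniformly
to a $C_2$-admissible function $u_\infty$.

\medbreak\noindent\textsl{The limit problem.}
On the curves $\gamma:[0,1]\to X$ going from $x_0$ to $\calB$, consider
$$\Phi(\gamma)=\calA(\gamma)-u_\infty(\gamma(1)).$$
Its minimizers form a nonempty set, which is compact for uniform convergence. By
lemma \ref{interior} they end in the interior of $\calB$, and by Marchal's
theorem they have no collisions on $(0,1]$. Hence there is $d_0>0$ such that the
distances of the chosen pairs are at least $2d_0$, along every minimizer and on
the whole of $[0,1]$.

\medbreak\noindent\textsl{The perturbed problem.}
Let $\mathcal C_n$ be the set of curves on $[0,1]$ going from $x_n$ to $\calB$,
along which the distances of the chosen pairs are at least $d_0$. On this set
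define
$$\Phi_n(\gamma)=\calA(\gamma)-\sum_K\mu_K^n\int_\gamma\alpha_K-u_n(\gamma(1)).$$
On $\mathcal C_n$ the integrals $\int_\gamma\alpha_K$ are continuous for uniform
convergence, and are bounded by $Cd_0^{-1}(1+\calA(\gamma))$.

By (\ref{holder}), we can join $x_n$ to $x_0$ in a time $T_n\to0$, with an action
tending to zero. Such a curve stays in an arbitrarily small neighbourhood of
$x_0$ when $n$ is large. Follow it by a minimizer of $\Phi$, linearly
reparametrized on $[T_n,1]$. This shows that $\mathcal C_n$ is nonempty for large
$n$, and that $\limsup(\inf\Phi_n)\leq\min\Phi$. Since $\mu_K^n\to0$, it follows
that $\Phi_n$ has a minimizer $\gamma_n$ for large $n$, and that the actions
$\calA(\gamma_n)$ are bounded. A subsequence converges uniformly, and by lower
semicontinuity its limit minimizes $\Phi$. Consequently, for some large $n$, the
curve $\gamma_n$ ends in the interior of $\calB$, and the chosen pairs stay at
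distance greater than $d_0$ along it.

\medbreak\noindent\textsl{Conclusion.}
A uniformly small variation of $\gamma_n$ with fixed ends stays in $\mathcal C_n$
and does not change the integrals of the closed forms $\alpha_K$. So it cannot
decrease the action. On an interval $[t_1,t_2]$, any curve with the same ends as
$\gamma_n$ and no greater action stays within
$(2\calA(\gamma_n)(t_2-t_1))^{1/2}$ of $\gamma_n(t_1)$. Thus $\gamma_n$ is a
global minimizer of the action on every short enough interval. By Marchal's
theorem it has no collisions on $(0,1]$, and it solves Newton's equations there.

The endpoint is free to move in every direction. The first variation formula and
(\ref{primitive}) give
$$\sp{\dot\gamma_n(1)}{dx}=du_n+\sum_K\mu_K^n\alpha_K=\sp{v_n(\gamma_n(1))}{dx}.$$
Hence $\dot\gamma_n(1)=v_n(\gamma_n(1))$. By proposition \ref{graph}(a),
$\gamma_n$ extends to a motion from $x_n$ with the required final behaviour. This
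is a contradiction.
\end{proof}

\section{Regular configurations}

We now prove theorem \ref{regular}. For two bodies $V=0$ and there is nothing to
prove. For three bodies the statement belongs to the known linear theory of the
Lagrange solutions \cite{Moe,HLS,HO}. We give a direct argument, which also
serves for more bodies.

Let $H$ be a real linear symmetric operator on a Hermitian space. In this section
a prime denotes $d/d\varphi$. On $H^1_0(-\pi,\pi)$ consider the quadratic form
$$Q_H(\eta)=\int_{-\pi}^{\pi}|\eta'|^2+2\sp{i\eta}{\eta'}
+\frac{\sp{H\eta}{\eta}}{1+\cos\varphi}\;d\varphi\,.$$
By Hardy's inequality it is bounded and depends continuously on $H$. It vanishes
on any solution of (\ref{jacobi}) in $H^1_0$. Call $H$ \textsl{good} if it is
positive definite and $Q_H$ is coercive. This is an open condition, and it is
preserved by orthogonal sums of Hermitian spaces. A minimal configuration with a
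good operator is regular.

Up to scale, the minimal configurations are the minimizers on $\C^N$ of
$$\calU(x)=\tfrac12|x|^2+U(x).$$
By homogeneity, $H$ is the restriction to $V$ of the Hessian of $\calU$ at such a
minimizer.

\subsection{Three bodies.}

\begin{lemma}\label{block}
A positive definite symmetric operator on $\C$ with trace at least $3$ is good.
\end{lemma}

\begin{proof}
Let $H_\pm\eta=\frac32(\eta\pm\bar\eta)$ and $\chi=\tan(\varphi/2)$, so that
$\chi'=\frac12(1+\chi^2)=(1+\cos\varphi)^{-1}$. We have the identities
$$Q_{H_\pm}(\eta)=\int_{-\pi}^\pi
\big|\eta'+\tfrac12(\chi+i)(2\eta\pm\bar\eta)\big|^2d\varphi\,.$$
Indeed, for the sign $+$ and $\eta=f+ig$, the integrand on the right is
$$f'^2+g'^2+3\chi ff'+\chi gg'+3fg'-f'g+\tfrac92\chi'f^2+\tfrac12\chi'g^2.$$
For test functions, integration by parts turns it into
$|\eta'|^2+2(fg'-f'g)+3\chi'f^2$. The identity extends to $H^1_0$ by density, and
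the other sign follows on replacing $\eta$ by $i\eta$.

The two expressions under the squares differ by $(\chi+i)\bar\eta$. Thus
$Q_{H_+}+Q_{H_-}$ controls $\int(1+\chi^2)|\eta|^2$, and then also
$\int|\eta'|^2$. After a rotation, the given operator is at least
$\lambda H_++(1-\lambda)H_-$ for some $\lambda\in(0,1)$. Hence it is good.
\end{proof}

Normalize the total mass to $1$. On $X$ we have
$\calU=\sum m_im_j(\frac12r_{ij}^2+r_{ij}^{-1})$. For $N=3$ the minimizers are
therefore the triangles with unit sides, and
$$\sp{H\eta}{\eta}=3\sum_{i<j}m_im_j
\big(\mathrm{Re}\,\overline{(r_i-r_j)}(\eta_i-\eta_j)\big)^2.$$
This is positive on the complex line $V$, since a nondegenerate triangle is
infinitesimally rigid. Moreover $\sp{H\eta}\eta+\sp{Hi\eta}{i\eta}=3|\eta|^2$, so
the trace is $3$. By lemma \ref{block}, equilateral configurations are regular
for all masses.

\subsection{Adding small masses.}

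We keep track of the Hessians which can appear when further bodies are added. For
a symmetric operator $B$ on $\C$ with eigenvalues $b_1>b_2>0$, let $B^\sharp$
have the same eigenlines, with eigenvalues $b_1-b_2$ and $3b_2$. Let $\calG_0$ be
the set of good operators on $\C$. Let $\calG_{j+1}$ be the set of $B\in\calG_j$
with distinct eigenvalues and $B^\sharp\in\calG_j$. These sets are open. The
class of positive definite operators with trace at least $3$ and $b_1/b_2$
irrational is stable under $B\mapsto B^\sharp$. By lemma \ref{block} it is
contained in every $\calG_j$.

For a configuration $x$ of $n$ bodies, and $z\in\C$, put
$$\Psi_x(z)=\frac12|z|^2+\sum_{i=1}^n\frac{m_i}{|z-r_i|}\,.$$
We say that the masses $m=(m_1,\dots,m_n)$ have property $(P_j)$ if, for every
minimizer $x$ of $\calU$, the operator $H$ is good and the Hessian of $\Psi_x$ at
each of its global minima belongs to $\calG_j$. By compactness of the sets of
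minimizers, this is an open condition on $m$.

For two bodies of total mass $1$, the minima of $\Psi_x$ are the two equilateral
points. The Hessian there has trace $3$ and determinant $\frac{27}4m_1m_2$. So
every $(P_j)$ holds, except possibly for countably many values of $m_1$. Starting
from $(P_{N-2})$, the next lemma completes the proof of theorem \ref{regular}.

\begin{lemma}
If $m$ has property $(P_{j+1})$, then $(m,\varepsilon)$ has property $(P_j)$ for
every small enough $\varepsilon>0$.
\end{lemma}

\begin{proof}
It suffices to argue along subsequences of a sequence $\varepsilon\to0$. For the
enlarged system, the function to be minimized is
$\calU(x)+\varepsilon\Psi_x(z)$. If $(x_\varepsilon,z_\varepsilon)$ is a
minimizer, then $z_\varepsilon$ minimizes $\Psi_{x_\varepsilon}$. We may assume
that $(x_\varepsilon,z_\varepsilon)\to(x,z)$, where $x$ minimizes $\calU$ and $z$
minimizes $\Psi_x$. Let $B\in\calG_{j+1}$ be the Hessian of $\Psi_x$ at $z$.

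In the orthonormal coordinates $(m_i^{1/2}r_i,\varepsilon^{1/2}z)$, the mixed
second derivatives in $x$ and $z$ are $O(\varepsilon^{1/2})$. Hence the space $V$
of the enlarged system converges to $V\oplus\C$, and its operator converges to
$H\oplus B$. It is therefore good for small $\varepsilon$.

Next, let $q_\varepsilon$ be a global minimum of the new function
$$q\mapsto\Psi_{x_\varepsilon}(q)+\frac{\varepsilon}{|q-z_\varepsilon|}\,.$$
We may assume that $q_\varepsilon$ converges to a global minimum $q_0$ of
$\Psi_x$. If $q_0\neq z$, the Hessian at $q_\varepsilon$ converges to that of
$\Psi_x$ at $q_0$, which lies in $\calG_{j+1}\subset\calG_j$.

If $q_0=z$, write $q=z_\varepsilon+\varepsilon^{1/3}w$, subtract
$\Psi_{x_\varepsilon}(z_\varepsilon)$ and divide by $\varepsilon^{2/3}$. This does
not change the Hessian. The resulting functions converge, in $C^2$ on compact
subsets of $\C\setminus\{0\}$, to $\frac12\sp{Bw}w+|w|^{-1}$. Since $B$ is
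positive definite, the minimum points $w_\varepsilon$ stay in such a compact set.
The minima of the limit function lie on the eigenline of $b_2$, at $|w|^3=1/b_2$,
and its Hessian there is $B^\sharp\in\calG_j$.

In both cases the Hessian at $q_\varepsilon$ belongs to the open set $\calG_j$
for small $\varepsilon$.
\end{proof}

\end{document}
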